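# Beating Christofides in Nearly Linear Time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a randomized algorithm that, on a weighted graph with m edges, runs in m·polylog(m) time and returns a traveling salesman tour of cost at most 3/2 − 10⁻³⁴ times the Held–Karp bound. This improves both the ratio and the running time of the (3/2+ε)-approximation of Chekuri and Quanrud, which takes Õ(m/ε² + n^{1.5}/ε³) time. The main tool is a decomposition theorem for arbitrary graphs. After contracting a small fraction of the total length, a graph splits recursively into two-terminal pieces of small diameter.

## 1. Introduction

Let G = (V,E) be a connected graph with n vertices, m edges and costs c ≥ 0. A *tour* is a connected spanning Eulerian multigraph made of copies of edges of G. Shortcutting it gives a Hamiltonian cycle of no greater cost in the shortest-path metric. Every tour costs at least the Held–Karp bound

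HK = min { c(x) : x ≥ 0, x(δ(S)) ≥ 2 for all ∅ ≠ S ⊊ V }.  (1)

**Previous results.**

- Doubling a minimum spanning tree gives cost at most 2·HK in nearly linear time. To our knowledge, 2 was the best ratio known in nearly linear time for general sparse graphs.
- The Christofides–Serdyukov algorithm [Chr76, Ser78] gives (3/2)·HK [Wol80]. It runs in Õ(min(m^{1.5}, mn + n^{2.5})) time using [GT91].
- Chekuri and Quanrud [CQ18] obtain (3/2+ε)·HK in Õ(m/ε² + n^{1.5}/ε³) time. The second term comes from parity correction.
- Karlin, Klein and Oveis Gharan [KKO21, KKO22] proved that the maximum-entropy algorithm has ratio 3/2 − ε₀ with ε₀ > 10⁻³⁶. Gurvits, Klein and Leake [GKL24] improved this to ε₀ > 10⁻³⁴. That algorithm needs parity correction, an exact LP solution and a very accurate maximum-entropy distribution. Computing the distribution is a further bottleneck, as noted in [CQT21].

**New results.** We write Õ_ε(m) for f(ε)·m·log^C m, where C is an absolute constant.

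**Theorem 1.** There is a randomized algorithm that runs in O(m log^C m) time and, with high probability, returns a tour of cost at most (3/2 − 10⁻³⁴)·HK.

Let odd(J) be the set of odd-degree vertices of an edge multiset J. A *T-join* is an edge set J with odd(J) = T. Let τ(T) be the minimum cost of a T-join.

**Theorem 2.** Given an even set T ⊆ V and ε > 0, a T-join of cost at most τ(T) + ε·c(E) can be found with high probability in Õ_ε(m) time. In particular, the Chinese postman problem has a nearly linear time approximation scheme.

The gain below 3/2 comes from the analysis in [KKO22, GKL24], which we use as a black box. Any improvement of its constant, in the form (G) below, carries over with arbitrarily small loss. Our contribution is to attain this ratio in time that is optimal up to logarithmic factors. The constant factors are enormous, so the result is asymptotic.

**Outline.** Section 3 proves the decomposition theorem, and Section 4 derives Theorem 2. Section 5 reduces TSP to a highly connected graph of total cost O_ε(HK). Section 6 uses the decomposition to build an exactly feasible LP solution whose maximum-entropy distribution is a product. The factors containing expensive edges are small in total. It therefore suffices to sample each factor to accuracy 1/polylog(m), which Section 7 does.

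## 2. Tools

Graphs may have parallel edges, and arithmetic operations have unit cost. We use the following published results.

**(A)** A feasible x for (1) with c(x) ≤ (1+ε)HK can be computed with high probability in Õ(m/ε²) time [CQ17a].

**(B)** Let x be feasible for (1). In Õ(m/ε²) time one can compute a point z ≤ (1+ε)x of the spanning tree polytope and sample a tree with marginals z. The edge indicators are negatively correlated, so Chernoff bounds apply. (By the Tutte–Nash-Williams theorem, x admits a fractional tree packing of value 1. One approximates the packing by [CQ17b] and swap-rounds it [CVZ10, CQT21].)

**(C)** A (1−η)-approximate maximum-weight matching can be found in O(mη⁻¹ log η⁻¹) time [DP14].

**(D)** Let k be a constant. An unweighted multigraph can be preprocessed in nearly linear expected time so that min(k, edge connectivity of u and v) can be reported in logarithmic time [HKP07]. If the graph has constant edge connectivity, its cactus of minimum cuts can be built in nearly linear time [Gab16].

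**(E)** Given a connected unweighted multigraph on N vertices, one can compute in nearly linear time a laminar family 𝒜 of nonempty proper vertex sets. With probability at least 1 − 1/N it has the following property, for a polylogarithmic α. Every demand vector g with sum zero and |g(A)| ≤ |δ(A)| for all A ∈ 𝒜 can be routed with congestion α [RST14, Pen16].

**(F)** In a graph with N edges, let μ_θ give each spanning tree Q probability proportional to exp(θ(Q)). It can be sampled within total variation distance ζ in O(N log N log(N/ζ)) time [ALOVV21]. Moreover, μ_θ conditioned on e ∈ Q and μ_θ conditioned on e ∉ Q can be coupled so that the two trees differ by one edge exchange [FM92].

**(G)** Let x satisfy the constraints of (1) and x(δ(v)) = 2 for all v. Fix a vertex ρ. Let Q consist of a spanning tree of V − ρ drawn from the maximum-entropy distribution with marginals x, together with two independent edges at ρ, each equal to e with probability x_e/2. Then for every metric d, with zero distances allowed,

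E[τ_d(odd(Q))] ≤ (1/2 − ε₀)·d(x).

This is the matching bound that proves [KKO22, Theorem 1.1], with ε₀ > 10⁻³⁴ by [GKL24]. Those papers split ρ into two vertices at distance zero, each receiving half of every edge at ρ. Both are leaves of the sampled tree, and identifying them gives the form above.

## 3. The decomposition

For an edge set P, let ∂P be the set of vertices incident both to an edge in P and to an edge outside P.

A **hierarchy** of a connected graph with edge lengths is a rooted tree whose leaves are the edges of the graph. Its internal nodes are called *pieces*, and each is identified with the set of leaves below it. Each piece P has a label D_P and satisfies:

1. P is a connected subgraph and |∂P| ≤ 2.
2. The diameter of P, and the length of each edge of P, are at most D_P.

Let deg(P) be the number of children of P. The **weight** of the hierarchy is Σ_P deg(P)·D_P.

The next proof uses shifted breadth-first layers, as in the planar-graph schemes of Baker [Bak94] and Klein [Kle08].

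**Lemma 3.** Let G be connected with M edges of unit length, and let b ≥ 4 be an integer. In Õ_b(M) time one can find, with high probability, a set F of O(M/b) edges and a hierarchy of G/F of weight O_b(M log 2M). Here loops of G/F are kept.

*Proof.* Let G have n ≤ M+1 vertices. Fix a breadth-first tree with layers L₀, L₁, …. The *depth* of an edge is the smaller depth of its ends.

A *t-cluster* of L_a is a component of the graph on L_a that joins vertices at distance at most t in G. Let ν_a(t) be the number of t-clusters, and let κ(t) = Σ_a ν_a(t). Then κ is nonincreasing and κ(0) = n.

**Scales.** Put q = 12b and B = q^{b²}. Choose i uniformly from {0,…,b²−1}. Set w₀ = 0 and, for j ≥ 1,

w_j = 4·q^i·B^{j−1},  s_j = b·w_j.

The intervals [w_j/4, 3s_j) are pairwise disjoint over all pairs (i,j).

Let J be the last index with s_J ≤ n. If there is none, take F = ∅ and a single piece with label s₁. Otherwise choose σ uniformly modulo s_J, and for j ≤ J let

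A_j = {0} ∪ {a ≥ 1 : a ≡ σ mod s_j}.

Then A_{j+1} ⊆ A_j, and each a ≥ 1 belongs to A_j with probability 1/s_j.

**Blocks.** Fix j and write w = w_j, s = s_j. For consecutive a < a′ in A_j, the *slab* has vertex set L_a ∪ … ∪ L_{a′} and contains the edges of depth in [a,a′). In the slab, identify each w-cluster of L_a to a point, and likewise each w-cluster of L_{a′}. Call these the bottom and top clusters. The resulting components are the *blocks* of level j.

Every vertex of a block reaches L_a along at most s tree edges of the block. So a block has β ≥ 1 bottom clusters and β′ ≥ 0 top clusters. Call the block *dead* if β′ = 0.

Let π(v) be the ancestor of v in L_a. The bottom clusters of a block are connected through pairs π(u), π(v) of two kinds: uv is an edge of the block, or u and v are top vertices at distance at most w. Each such pair is joined in the block by a walk of at most 2s edges. Each such pair is also at distance at most 2s + w ≤ 3s in G.

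**The set F.** For j = 1,…,J, add the following edges to F.

(a) For each a ∈ A_j, add ν_a(w_{j−1}) − ν_a(w_j) paths of length at most w_j, so that every w_j-cluster of L_a lies in one component of F. This is possible because the w_{j−1}-clusters already do.

(b) In each block, connect the bottom clusters using β−1 of the walks above. If β′ ≥ 2, also connect each top cluster to the bottom by a tree path.

Afterwards, the bottom of each block is a single vertex of G/F. So is its top, if it has one.

**The size of F.** The expected number of edges added by (a) is at most

Σ_j (w_j/s_j)·(κ(w_{j−1}) − κ(w_j)) ≤ n/b.

For (b), fix a level. Let X = Σ(β−1), summed over its blocks, and let Y be the number of dead blocks. The bottom of a block lies in a single 3s-cluster, so the slab starting at a has at least ν_a(3s) blocks. Hence X ≤ Σ_{a∈A_j}(ν_a(w) − ν_a(3s)), and

E[sX | i] ≤ κ(w) − κ(3s).  (2)

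Every cluster of a layer in A_j occurs once as a bottom cluster and, except for the root, once as a top cluster. Thus Σβ′ = Σβ − 1, which gives Σ max(β′−1, 0) = X + Y − 1. So step (b) adds at most 4sX + 2s(Y−1) edges at this level.

Let Z be the number of vertices whose breadth-first subtree has height in [w/4, 3s). We claim that

Y − 1 ≤ 4Z/w.  (3)

If a < w/2, then L_a is a single cluster. Its slab then has one block, which is dead only if this is the last slab. So at most one dead block has a < w/2.

For any other dead block, choose a bottom vertex u and let p be its ancestor in L_{a−w/2}. All descendants of p in L_a are within distance w of u, so they lie in the block. Since the block is dead, p has no descendant in L_{a′}. The first w/4 vertices of the tree path from p to u are therefore counted by Z.

Different blocks of one slab give different vertices p, and different slabs give disjoint depth ranges. So these paths are disjoint, which proves (3).

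Now sum (2) and (3) over j and average over i. Since the intervals [w_j/4, 3s_j) are disjoint, step (b) adds at most (4n + 8bn)/b² edges in expectation. Hence E|F| = O(M/b).

**The hierarchy.** The edges of a level-(j−1) block lie in one level-j block. To see this, note that its slab lies in a level-j slab, and consider two vertices at distance at most w_{j−1} in its bottom or top layer. If that layer bounds the larger slab, they are identified there too. Otherwise a shortest path between them stays in the larger slab, because w_{j−1} < s_{j−1}.

For each level-j block, its edges outside F, if there are any, form a piece with label 2s_j. Add a root piece containing all edges of G/F, with label 2s_{J+1}. In G/F each piece is connected and has diameter at most its label.

A boundary vertex of a piece in G/F is a component of (V(G),F) that touches both an edge of the block and an edge outside it. It therefore contains a boundary vertex of the block's edge set in G. Such a vertex lies in the bottom or the top of the block. Thus |∂P| ≤ 2.

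The expected number of level-j blocks is at most 1 + n/s_j ≤ 2n/s_j. So the expected weight is at most

2s₁M + Σ_{j≤J} 2s_{j+1}·2n/s_j = O(BM log 2M).

**Running time.** To find the clusters and paths in (a), run a breadth-first search from all of L_a simultaneously, to distance w, as in [Meh88]. An edge uv with dist(u,L_a) + 1 + dist(v,L_a) ≤ w joins the sources nearest to u and to v. These pairs generate exactly the w-clusters, since every edge on a path of length at most w between two sources qualifies.

Each layer is scanned O(1) times per level. The pairs needed in (a) and (b) are selected by union–find. Their paths are marked by walking up the relevant search forest until a marked edge is met. Each of the O(log M) levels thus takes nearly linear time.

By Markov's inequality, both bounds hold up to a constant factor with probability at least 1/2. Both can be checked, so we repeat until they hold. ∎

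**Proposition 4.** Let H be connected with m edges, costs c and total cost W > 0, and let 0 < γ < 1. In Õ_γ(m) time one can find, with high probability,

- lengths ℓ ≥ 0 with Σ_e |c_e − ℓ_e| ≤ γW, and
- a hierarchy of (K,ℓ) of weight O_γ(W log 2m), where K is obtained from H by contracting the edges with ℓ_e = 0 and deleting loops.

*Proof.* Let u = γW/(2m). Subdivide each edge e into ⌊c_e/u⌋ + 1 *segments*, giving M ≤ 3m/γ segments in total. Apply Lemma 3 with b = Θ(1/γ) large enough that u|F| ≤ γW/2. Let ℓ_e be u times the number of segments of e outside F. Then Σ|c_e − ℓ_e| ≤ um + u|F| ≤ γW.

The contracted graph is a subdivision of K with its loops retained. Replace each piece P by the set P⁻ of edges of this graph all of whose surviving segments lie in P. Make each edge a child of the lowest piece containing it. We check the requirements.

*Diameter.* A shortest path in P between two vertices of K consists of whole edges. So P⁻ is connected, with diameter at most uD_P. An edge of P⁻ has at most 2D_P + 1 surviving segments, as its midpoint shows. So the label 3uD_P is valid.

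*Boundary.* Suppose v ∈ ∂P⁻ ∖ ∂P. Then all segments at v lie in P, but some edge at v is not in P⁻. Walk along that edge until it first leaves P. This happens at a subdivision vertex in ∂P, and that vertex determines v. Hence |∂P⁻| ≤ |∂P|.

*Number of children.* A new leaf child of P either contains a former leaf child of P, or has a subdivision vertex in the boundary of a child piece. So deg(P) at most triples.

Finally, delete loops and empty pieces. ∎

From now on we delete every piece whose only child is another piece. The hierarchy then has O(m) nodes, and every non-root piece has one or two boundary vertices.

The **terminals** of a leaf are its two ends, and the terminals of a piece P are the vertices of ∂P. Every terminal of P is a terminal of one of its children. A vertex shared by two children is a terminal of both.

## 4. Parity correction

**Lemma 5.** Let a connected graph have N edges, nonnegative costs and diameter at most D. A T-join of cost at most τ(T) + O(ηND) can be found in Õ(N/η) time.

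*Proof.* Split vertices using zero-cost edges so that all degrees are at most 3, keeping one copy of each vertex of T in T.

We use the standard matching gadget. An edge e = uv becomes two nodes (e,u) and (e,v), joined by an edge of cost c_e. The nodes at v form a zero-cost clique, which receives one extra node if deg(v) + [v∈T] is odd.

Every T-join extends to a perfect matching of the same cost. Conversely, any matching defines an edge set J of the same cost. This J has the correct parity at each vertex whose clique is fully matched.

Let N′ = O(N) be the number of nodes. Give each edge weight 2D minus its cost, and apply (C). The maximum weight lies between DN′ − τ(T) and DN′. If the returned matching leaves r nodes unmatched, then

D(N′ − r) − c(J) ≥ DN′ − τ(T) − ηDN′.

Thus c(J) + Dr ≤ τ(T) + ηDN′. At most r vertices have the wrong parity, and their number is even. Add, modulo 2, their paths to the root of a shortest-path tree. This costs at most Dr. ∎

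**Proposition 6.** Given a hierarchy of (K,ℓ) of weight ω, a T-join of length at most τ_ℓ(T) + O(ηω) can be found in Õ(|E(K)|/η) time.

*Proof.* A *partial solution* for a node C is a subset of C with the correct parity at every non-terminal vertex of C. Its *type* is the vector of its parities at the terminals. Since C is connected and degree sums are even, there are exactly two types if C has two terminals, and one type otherwise. With two terminals, let d_C be their distance in C.

Working upwards, we compute for each type p a number A_C(p) and an implicit partial solution of length at most A_C(p). We maintain two invariants:

1. A_C(p) exceeds the optimum for type p by at most O(η)·Σ deg(P)D_P, summed over the pieces in the subtree of C.
2. If there are two types, their values differ by at most d_C.

Leaves are solved exactly.

At a piece P, form a graph Γ on the terminals of its children, with one edge for each child that has two terminals. With lengths d_C, the graph Γ is connected and has the same distances as P. Give the edge of C the cost |A_C(0) − A_C(1)|. By invariant 2, Γ has diameter at most D_P under these costs.

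Start with the cheaper type in every child. Switching a child's type flips the parities at its two terminals. So the sets of switches that produce a given type p for P are exactly the T′-joins of Γ, for a set T′ determined by p. Apply Lemma 5, and let A_P(p) be the sum of the chosen values of the children. An optimal partial solution for P restricts to partial solutions for its children, so invariant 1 follows.

If A_P(p) > A_P(1−p) + d_P, replace the solution of type p. Take the solution of type 1−p, switch along a shortest path of Γ between the terminals of P, and set A_P(p) = A_P(1−p) + d_P. This gives invariant 2.

A partial solution for the root is a T-join. We recover it by following the stored choices downwards. ∎

**Proof of Theorem 2.** Assume W = c(E) > 0, and apply Proposition 4 with γ = ε/3. Project T to K modulo 2. An optimal T-join projects to a join of ℓ-length at most τ(T) + γW.

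Apply Proposition 6 with 1/η = O_γ(log 2m), so that its error is at most γW. Extend the result to a T-join of G inside a spanning forest of the edges with ℓ_e = 0. Its c-cost is at most τ(T) + 3γW.

The Chinese postman optimum is c(E) + τ(odd(E)), which gives the last assertion. ∎

## 5. A light, highly connected multigraph

The idea of repairing the fundamental cuts of a union of random trees is from [KKOZ22].

**Lemma 7.** For every 0 < ε < 1/2 there is an even k = k(ε) ≥ 6 with the following property. Given x feasible for (1), one can construct in Õ_ε(m) time a k-edge-connected spanning multigraph H, made of O_ε(m) copies of edges of G, with

E[c(H)] ≤ (1+ε)²·(k/2)·c(x).

*Proof.* We may assume x ≤ 2. Put y = (1+ε)x and take z ≤ y from (B). Perform k/2 independent rounds. In each round, add a tree sampled by (B). Also add y_e − z_e copies of each edge e, rounding this number independently and without bias to an adjacent integer. Call the union H₀.

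For each sampled tree Q and each e ∈ Q, add k more copies of e if the fundamental cut of e in Q has fewer than k edges of H₀. All fundamental cut sizes of a tree can be computed in nearly linear time using lowest common ancestors. Call the result H.

A cut with fewer than k edges of H₀ is crossed exactly once by one of the k/2 trees, so it is repaired. Hence H is k-edge-connected.

Condition on one tree Q and fix e ∈ Q. For large k, the other rounds contribute at least (1+ε)(k−2) ≥ (1+ε/2)k edges to its fundamental cut in expectation. By the Chernoff bound, a repair occurs with probability exp(−Ω(ε²k)). Choose k so that this is at most ε/k. The repairs then cost at most ε(k/2)c(z) in expectation, while E[c(H₀)] = (k/2)c(y). ∎

This already gives ratio 3/2 + O(ε) in Õ_ε(m) time without using (G). By Wolsey's argument [Wol80], τ(T) ≤ c(H)/k in H for every even T. So one can correct the parities of a minimum spanning tree by applying Theorem 2 to H with accuracy ε/k.

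## 6. An exact LP solution with small factors

In this section k ≥ 6 is an even constant. The graph (K,ℓ) is loopless and k-edge-connected, has at least two vertices, and has a hierarchy of weight ω.

### 6.1 Separating the pieces

For each piece P, create a *copy* (v,P) of every terminal v of a child of P. A leaf child uv of P becomes a *real edge* between (u,P) and (v,P), of the same length. If P has parent P′ and v ∈ ∂P, join (v,P) to (v,P′) by a *link of P*. A link is a bundle of parallel edges of length zero.

All copies of v are connected by links. Indeed, each copy is linked downwards to a copy that carries a real edge at v. Also, if two leaves are incident to v, then v is in the boundary of every piece strictly between either leaf and their lowest common ancestor. Thus contracting all links recovers K.

First give every link k/2 edges. For each link f, use (D) to compute the edge connectivity λ_f of its ends in this graph, truncated at k. So k/2 ≤ λ_f ≤ k. Now enlarge every link f to 3k/2 − λ_f edges, and call the result K′.

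The graph K′ is k-edge-connected:

- A cut containing no link is a cut of K.
- A cut containing two links has at least k edges.
- A cut containing exactly one link f had at least λ_f edges and gained k − λ_f.

Let V_P be the set of copies belonging to P and its descendants. The edges leaving V_P are exactly the links of P. The real edges inside V_P are exactly the edges of P. Call a vertex set of K′ *tight* if exactly k edges leave it.

**Lemma 8.** For a non-root piece P, either V_P is tight or the following holds. P has two links f and g. One of V_P and its complement is partitioned into tight sets U₁ and U₂, with δ(U₁) = f ∪ Y, δ(U₂) = g ∪ Y and |Y| < k/2.

*Proof.* If P has one link f, then λ_f = k/2 and V_P is tight. Suppose it has two links, with λ_f ≤ λ_g. If λ_f = k, then V_P is again tight.

Otherwise take a cut that, before enlargement, has λ_f < k edges and separates the ends of f. It contains no other link. So it separates either the two ends of f and g inside V_P, or their two ends outside V_P.

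Let U be V_P in the first case and its complement in the second. The cut splits U into U₁, which meets f, and U₂, which meets g. The set Y of edges between U₁ and U₂ has size at most λ_f − k/2. In K′, each of f and g has at most 3k/2 − λ_f edges. Thus at most k edges leave each U_i, and so both are tight. ∎

### 6.2 Making all degrees two

Replace each vertex of K′, of degree d ≥ k, by a *gadget*: the square of a cycle on d vertices. Attach one of the d *outer* edges to each gadget vertex. Gadget edges have length zero. Call the resulting graph R, and set

x_e = 2/k on outer edges,  x_e = (k−1)/(2k) on gadget edges.

Then x(δ(v)) = 2 for every v, and ℓ(x) = (2/k)·ℓ(K). Each x_e is a multiple of 1/(2k) and is at least 2/k.

We check the cut constraints. In the square of a cycle on d ≥ 6 vertices, a cut with at least two vertices on each side has at least six edges. For a single arc it has exactly six. Otherwise it has at least four cycle edges, and its size is even. If it contains no chord, then the two sides alternate and it has d edges.

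Consider a cut of R. If it splits no gadget, its value is at least 2 because K′ is k-edge-connected. If it contains at least six gadget edges, its value is at least 3(k−1)/k ≥ 2.

In the remaining case the cut splits exactly one gadget, by separating a single vertex v. This contributes 2 − 2/k. The cut also contains an outer edge, since otherwise moving v would give a cut of K′ with one edge. Hence x satisfies the hypothesis of (G).

### 6.3 Factors

Choose ρ in the gadget of a copy belonging to the root piece. Call S ⊆ V(R) *tight* if x(δ(S)) = 2. We identify a vertex set of K′ with the union of its gadgets, which preserves tightness.

Let 𝓛 be a maximal laminar family of tight sets avoiding ρ. It contains V(R) − ρ and all its singletons.

To compute 𝓛, apply (D) to the multigraph with multiplicities 2k·x, and root the cactus at ρ, treating tree edges as 2-cycles. For each cycle, let S₁,…,S_p be the vertex sets hanging from its non-top nodes, in order. Take all S_i and all prefixes S₁ ∪ … ∪ S_i. Any other tight set avoiding ρ has the form S_i ∪ … ∪ S_j with 1 < i < j, and so crosses a prefix. Hence this family is maximal.

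For each non-singleton S ∈ 𝓛, its **factor** Φ is the graph R[S] with the children of S in 𝓛 contracted. The factors partition the edges of R − ρ, and they can be found using lowest common ancestors. Write |Φ| for the number of edges of Φ.

For a set U of vertices of Φ, let δ_R(U) be the cut of R defined by their union. Every vertex of Φ is a tight set, so

x(E_Φ(U)) = |U| − x(δ_R(U))/2.  (4)

This equals |U| − 1 for U = V(Φ). By maximality of 𝓛, it is strictly smaller than |U| − 1 for every proper U with |U| ≥ 2. Thus x restricted to Φ lies in the spanning tree polytope of Φ, in its interior relative to the hyperplane x(Φ) = |V(Φ)| − 1.

Any union of spanning trees of the factors is a spanning tree of R − ρ. Conversely, a random spanning tree with marginals x almost surely induces a tree on every S ∈ 𝓛, since x(E(S)) = |S| − 1. So it is such a union. By subadditivity of entropy, **the maximum-entropy distribution on R − ρ is the product of the maximum-entropy distributions on the factors.**

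**Lemma 9.** Let ℓ_Φ be the largest edge length in Φ. Then Σ_Φ |Φ|·ℓ_Φ = O(kω).

*Proof.* First, E(S) is a union of factors for every tight S avoiding ρ. Otherwise some factor has edges e ∈ E(S) and f ∉ E(S). Moving a little weight from f to e keeps x in the polytope of that factor, and hence in the spanning tree polytope of R − ρ. But it violates x(E(S)) ≤ |S| − 1.

For a piece P, let Ê_P consist of E(V_P) and the links of P. We claim that each non-root P has a set X_P of fewer than k/2 edges such that every factor meeting E(V_P) ∖ X_P is contained in Ê_P. Apply Lemma 8.

- If V_P is tight, take X_P = ∅.
- If V_P = U₁ ∪ U₂, take X_P = Y. Both E(U₁) and E(U₂) are unions of factors.
- If the complement of V_P is U₁ ∪ U₂, assume by symmetry that ρ ∈ U₂. Then U₁ and U₁ ∪ V_P are tight and avoid ρ. So E(U₁ ∪ V_P) ∖ E(U₁) = E(V_P) ∪ f is a union of factors. Take X_P = ∅.

Charge each factor Φ to a lowest piece P with Φ ⊆ Ê_P. All real edges of Φ belong to P, so ℓ_Φ ≤ D_P.

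For every child piece C of P, the claim gives Φ ∩ E(V_C) ⊆ X_C. So each edge of Φ either lies in some X_C or touches the gadget of a copy (v,P). There are O(k·deg(P)) such edges. The factors are edge-disjoint, so summing over P proves the lemma. ∎

## 7. Sampling one factor

We fit the distribution by stochastic mirror descent. Following Sherman's approach to maximum flow [She13], we use a congestion approximator as a preconditioner.

**Lemma 10.** Let Φ be a factor with N edges and maximum-entropy distribution μ, and let 0 < η < 1/2. In N·poly(k, 1/η, log 2N) time one can sample a spanning tree Q̃ of Φ with the following property. For every function φ on spanning trees that changes by at most L under an edge exchange,

|E φ(Q̃) − E_μ φ| = O(ηLN).

*Proof.* Assume N ≥ 2. Define the convex function

f(θ) = ln Σ_Q exp(θ(Q)) − ⟨θ,x⟩.

Its gradient is E_{μ_θ}[1_Q] − x. Since x lies in the relative interior of the polytope, f has a minimizer θ\*, and μ = μ_{θ\*}. Direct substitution gives

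KL(μ ‖ μ_θ) = f(θ) − f(θ\*).  (5)

Form the line multigraph of Φ, joining two edges once for each common end. For ∅ ≠ A ⊊ E(Φ), let cut(A) be the size of the cut defined by A in this graph. Let ∂A be the boundary of A in Φ. Degrees in Φ are at most k, so

|∂A| ≤ cut(A) ≤ k²·|∂A|.

Let V(θ) be the sum of |θ_e − θ_{e′}| over the edges ee′ of the line multigraph.

**Step 1: gradients are bounded.** Let rk denote graphic rank. For every spanning tree Q, the number |Q ∩ A| lies between |V(Φ)| − 1 − rk(Aᶜ) and rk(A). Hence so does x(A). A nonempty edge set touching t vertices has rank at most t − 1, so this interval has length at most |∂A|. Therefore

| |Q ∩ A| − x(A) | ≤ cut(A).  (6)

**Step 2: the optimum is bounded.** Let U be the vertex set of a component of A. By (4), its contribution to rk(A) − x(A) is

(x(δ_R(U))/2 − 1) + x(E_Φ(U) ∖ A).

If U ≠ V(Φ), then x(δ_R(U)) ≥ 2 + 1/(2k), so the first term is at least x(δ_R(U))/(10k). If U = V(Φ), the first term is zero and no edge of Φ leaves U.

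In both cases the contribution is at least 1/(10k) times the weight of the edges of Φ outside A that touch U. That weight is at least |U ∩ ∂A|/k. Summing over the components gives

rk(A) − x(A) ≥ |∂A|/(10k²) ≥ cut(A)/(10k⁴).

Let A_t = {e : θ\*_e ≥ t}. By the greedy algorithm for maximum spanning trees,

N ≥ f(0) ≥ f(θ\*) ≥ max_Q θ\*(Q) − ⟨θ\*,x⟩ = ∫ (rk(A_t) − x(A_t)) dt ≥ V(θ\*)/(10k⁴).

Thus V(θ\*) ≤ 10k⁴N.

**Step 3: preconditioning.** If N > 1/η, obtain 𝒜 and α by applying (E) to the line multigraph. This fails with probability at most η. If N ≤ 1/η, take the singletons and α = 2kN, which is valid by routing along a spanning tree. Assume for now that 𝒜 is valid.

Put ‖g‖ = max_{A∈𝒜} |g(A)|/cut(A) and Λ = 10k⁴αN. A vector g with sum zero is the divergence of a flow of congestion at most α‖g‖. Hence

|⟨g,θ\*⟩| ≤ α‖g‖·V(θ\*) ≤ Λ‖g‖.  (7)

**Step 4: optimization.** Run the Hedge algorithm [FS97] for I rounds. Its experts are the O(N) vectors ±Λ·1_A/cut(A), for A ∈ 𝒜.

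In round t, let θ_t be the current convex combination of the experts. Use (F) to sample Q_t from μ_{θ_t} within total variation distance ζ. Put g_t = 1_{Q_t} − x, and give expert v the loss ⟨g_t,v⟩. Since 𝒜 is laminar, a round takes nearly linear time.

By (6), all losses lie in [−Λ,Λ]. Let ḡ be the average of the g_t. By (7), the best expert has average loss −Λ‖ḡ‖ ≤ ⟨ḡ,θ\*⟩. The regret bound therefore gives, for every outcome,

(1/I) Σ_t ⟨g_t, θ_t − θ\*⟩ ≤ O(Λ·√(log(2N)/I)).

By (6) and (7), |⟨1_Q − x, θ_t − θ\*⟩| ≤ 2Λ for every tree Q. So the conditional expectation of the t-th term is at least

⟨∇f(θ_t), θ_t − θ\*⟩ − 4ζΛ ≥ f(θ_t) − f(θ\*) − 4ζΛ.

Take ζ = η²N/Λ and I = ⌈ζ⁻² log 2N⌉. Both 1/ζ and I are poly(k, 1/η, log 2N). Let θ̄ be the average of the θ_t. Convexity and (5) give

E[KL(μ ‖ μ_θ̄)] = O(η²N).  (8)

The output Q̃ is a sample from μ_θ̄, within total variation distance η.

**Step 5: from divergence to expectations.** We use a martingale argument as in [PP14]. Fix ν = μ_θ̄ and reveal the N edge indicators one at a time. Each conditional law is a weighted spanning tree distribution on a minor of Φ. By the coupling in (F), each increment of the Doob martingale of φ lies in an interval of length L. Hoeffding's lemma gives

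ln E_ν exp(t(φ − E_ν φ)) ≤ t²L²N/8 for all real t.

By the variational inequality for relative entropy, t(E_μ φ − E_ν φ) ≤ KL(μ‖ν) + t²L²N/8. Optimizing over t yields

|E_μ φ − E_ν φ| ≤ L·√(N·KL(μ‖ν)/2).

By (8) and Jensen's inequality, the right side has expectation O(ηLN). The range of φ has length at most LN. So the final sampling error and a possible failure of (E) add only O(ηLN). ∎

## 8. Proof of Theorem 1

Fix a small constant ε > 0. Let k = k(ε) be as in Lemma 7, and put γ = ε/k. One run of the algorithm proceeds as follows.

1. Compute H using (A) and Lemma 7, and let W = c(H). If W = 0, return a doubled spanning tree of H.
2. Apply Proposition 4 to get (K,ℓ) and a hierarchy of weight ω. As a contraction of H, the graph K is k-edge-connected. If K is a single vertex, go to step 5 with the empty tour. Otherwise choose η with 1/η = O_ε(log 2m) and ηkω ≤ γW.
3. Construct R, x and the factors. Sample each factor independently by Lemma 10, and add the two random edges at ρ as in (G). The real edges chosen form a connected spanning multigraph Q_K of K.
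4. Add an odd(Q_K)-join computed by Proposition 6. Remove pairs of copies until each edge is used at most twice. This gives a tour of K.
5. Add a spanning forest of the edges of H with ℓ_e = 0. Each tree of this forest now contains an even number of odd-degree vertices. Correct them by duplicating edges of that tree.

The result is a tour of G, and the run takes Õ_ε(m) time. Each edge of H is used at most twice, so the c-cost of the tour exceeds its ℓ-length by at most 2γW.

**Expected cost.** Condition on steps 1 and 2. For an edge multiset Q of R, let Q_K be its real edges, and put

Ψ(Q) = ℓ(Q_K) + τ_ℓ(odd(Q_K)),

where the join is taken in K. Let d be the shortest-path metric of K, pulled back to V(R). Then d(x) ≤ ℓ(x). An odd(Q)-join under d projects to an odd(Q_K)-join of no greater length. So if Q has the exact distribution in (G), then

E Ψ(Q) ≤ (3/2 − ε₀)·ℓ(x) ≤ (3/2 − ε₀)·(2/k)·(1+γ)W.

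An edge exchange inside Φ changes Ψ by at most 4ℓ_Φ. Both the exact distribution and the sampled distribution are products over the factors, so we can pass from one to the other one factor at a time. By Lemmas 9 and 10, the expectation of Ψ changes in total by

O(η)·Σ_Φ |Φ|·ℓ_Φ = O(ηkω) = O(γW).

Step 4 loses a further O(ηω) = O(γW). The expected cost of the tour is therefore at most

(3/2 − ε₀)·(2/k)·W + O(γW) = (3/2 − ε₀ + O(ε))·(2/k)·W.

By Lemma 7 and (A), the unconditional expected cost is at most (3/2 − ε₀ + O(ε))·HK. The constant in O(ε) is absolute.

**High probability.** Apart from the failure already counted in Lemma 10, the subroutines fail or exceed their time budgets with probability 1/poly(m). We return a doubled minimum spanning tree whenever a run does not produce a cheaper tour. Failures then add at most ε·HK to the expectation, provided m exceeds a constant. Smaller instances are solved exactly, and their optimum satisfies the bound by (G).

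By Markov's inequality, one run is within a factor 1+ε of the bound on its expectation with probability at least ε/(1+ε). So with high probability the best of O(ε⁻¹ log m) independent runs costs at most (3/2 − ε₀ + O(ε))·HK. Since ε₀ > 10⁻³⁴, a sufficiently small absolute constant ε proves Theorem 1. ∎

## References

- [ALOVV21] N. Anari, K. Liu, S. Oveis Gharan, C. Vinzant, T.-D. Vuong. Log-concave polynomials IV. STOC 2021.
- [Bak94] B. Baker. Approximation algorithms for NP-complete problems on planar graphs. JACM, 1994.
- [Chr76] N. Christofides. Worst-case analysis of a new heuristic for the travelling salesman problem. CMU report, 1976.
- [CQ17a] C. Chekuri, K. Quanrud. Approximating the Held–Karp bound for metric TSP in nearly-linear time. FOCS 2017.
- [CQ17b] C. Chekuri, K. Quanrud. Near-linear time approximation schemes for some implicit fractional packing problems. SODA 2017.
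- [CQ18] C. Chekuri, K. Quanrud. Fast approximations for Metric-TSP via linear programming. arXiv:1802.01242.
- [CQT21] C. Chekuri, K. Quanrud, M. Torres. Fast approximation algorithms for bounded degree and crossing spanning tree problems. APPROX 2021; arXiv:2011.03194.
- [CVZ10] C. Chekuri, J. Vondrák, R. Zenklusen. Dependent randomized rounding via exchange properties of combinatorial structures. FOCS 2010.
- [DP14] R. Duan, S. Pettie. Linear-time approximation for maximum weight matching. JACM, 2014.
- [FM92] T. Feder, M. Mihail. Balanced matroids. STOC 1992.
- [FS97] Y. Freund, R. Schapire. A decision-theoretic generalization of on-line learning and an application to boosting. JCSS, 1997.
- [Gab16] H. Gabow. The minset-poset approach to representations of graph connectivity. ACM Trans. Algorithms, 2016.
- [GKL24] L. Gurvits, N. Klein, J. Leake. From trees to polynomials and back again: new capacity bounds with applications to TSP. ICALP 2024; arXiv:2311.09072.
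- [GT91] H. Gabow, R. Tarjan. Faster scaling algorithms for general graph-matching problems. JACM, 1991.
- [HKP07] R. Hariharan, T. Kavitha, D. Panigrahi. Efficient algorithms for computing all low s-t edge connectivities and related problems. SODA 2007.
- [KKO21] A. Karlin, N. Klein, S. Oveis Gharan. A (slightly) improved approximation algorithm for metric TSP. STOC 2021.
- [KKO22] A. Karlin, N. Klein, S. Oveis Gharan. A (slightly) improved bound on the integrality gap of the subtour LP for TSP. FOCS 2022; arXiv:2105.10043.
- [KKOZ22] A. Karlin, N. Klein, S. Oveis Gharan, X. Zhang. An improved approximation algorithm for the minimum k-edge connected multi-subgraph problem. STOC 2022.
- [Kle08] P. Klein. A linear-time approximation scheme for TSP in undirected planar graphs with edge-weights. SIAM J. Comput., 2008.
- [Meh88] K. Mehlhorn. A faster approximation algorithm for the Steiner problem in graphs. Inf. Process. Lett., 1988.
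- [Pen16] R. Peng. Approximate undirected maximum flows in O(m polylog(n)) time. SODA 2016.
- [PP14] R. Pemantle, Y. Peres. Concentration of Lipschitz functionals of determinantal and other strong Rayleigh measures. Combin. Probab. Comput., 2014.
- [RST14] H. Räcke, C. Shah, H. Täubig. Computing cut-based hierarchical decompositions in almost linear time. SODA 2014.
- [Ser78] A. Serdyukov. On some extremal walks in graphs. Upravlyaemye Sistemy, 1978.
- [She13] J. Sherman. Nearly maximum flows in nearly linear time. FOCS 2013.
- [Wol80] L. Wolsey. Heuristic analysis, linear programming and branch and bound. Math. Programming Study, 1980.
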